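\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}

\title{Pruned mobiles and the scaling limit of non-bipartite planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Large random planar maps are expected to converge to the Brownian sphere under very mild constraints. For prescribed numbers of vertices and faces, and for prescribed face degrees, this is known for bipartite maps. In this work, we allow faces of odd degree. We prove that a uniform planar map with $V$ vertices and $f$ faces converges to the Brownian sphere, at an explicit scale, as soon as $V$ and $f$ tend to infinity. This confirms predictions of Fusy--Guitter and a conjecture of Curien--Kortchemski--Marzouk. Under a moment condition, we obtain the same limit for prescribed face degrees of which a positive proportion is odd. The proofs adapt the pruning method that Hahn used for double Hurwitz numbers.
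\end{abstract}

\maketitle

\section{Introduction}
A planar map is a connected graph drawn on the sphere, up to deformation. Maps encode ramified coverings of the Riemann sphere and serve as discrete models of random geometry. A central problem is to determine which families of maps converge, after rescaling distances, to the random metric space called the \textit{Brownian sphere}. The answer depends on how much of the map is prescribed, and it is much better understood for bipartite maps than for general ones.\par
\textbf{Prescribed size.} Le Gall \cite{LG13} and Miermont \cite{Mie13} proved the convergence for quadrangulations, and \cite{LG13} also covers triangulations and $2p$-angulations. Uniform maps with $n$ edges were treated in \cite{BJM14}. Odd-angulations and regular critical Boltzmann maps were treated in \cite{AA21}. In all these results, one size parameter is fixed and distances are of order $n^{1/4}$.\par
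\textbf{Prescribed numbers of vertices and faces.} Fusy and Guitter \cite{FG14} predicted that distances in a uniform map with $n$ edges have order $(n^2/f)^{1/4}$ if the number $f$ of faces is small, and order $V^{1/4}$ if the number $V$ of vertices is small. For bipartite maps, Kortchemski and Marzouk \cite{KM23} proved convergence to the Brownian sphere whenever $V,f\to\infty$. For general maps with $1\ll f\ll n$, the convergence is \cite[Conjecture 18]{CKM22}.\par
\textbf{Prescribed face degrees.} Marzouk proved the convergence for bipartite maps with a given degree sequence, first under a second moment condition \cite{Mar18} and then in the absence of macroscopic faces \cite{Mar22}. The non-bipartite case is recorded as open in \cite{CKM22}.\par
\textbf{Pruning.} Do and Norbury \cite{DN18} reduced single Hurwitz numbers to a count of graphs without leaves. Hahn \cite{Hah18} removed loop faces of both colours from Hurwitz galaxies. He showed that the ways to reverse this process are counted by forests, with a multiplicity that depends on the core only through its numerical data. A related decomposition of sparse maps is used in \cite{CKM22}.\par
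In this work, we carry this scheme over to the mobile of a planar map, whose two colours stand for vertices and faces. We prune loop faces and digons, and cut the remaining core into \textit{clusters} of faces. For a uniform map, there are about $\min(V,f)$ clusters, however unbalanced $V$ and $f$ are. The number of ways to glue further faces or vertices into them varies slowly. This lets us impose the exact size at a cost that is polynomial in $\min(V,f)$.\par
We obtain two results. Theorem \ref{thm:main1} gives the convergence of uniform maps for all $V,f\to\infty$, and so proves the conjecture above. Theorem \ref{thm:main2} gives the convergence for non-bipartite degree sequences under a moment condition. To our knowledge, both are new.\par
Several other ingredients are taken from the literature. Merging vertices to eliminate one type from a tree is an idea of Miermont \cite{Mie08}. The tree in Construction \ref{con:prune} is that of Janson--Stef\'ansson \cite{JS15}, used with labels as in \cite{Mar18}. Concentration along all ancestral lines goes back to \cite{MM03}. The identification of the metric is Le Gall's re-rooting argument \cite{LG13,BJM14}. The parameter $r$ below comes from the enumeration of maps by vertices and faces \cite{Arq85,BCR93}.

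\subsection{Structure of the paper}
Section \ref{sec:pre} recalls mobiles and the Brownian sphere. In Section \ref{sec:main}, we set up the pruning correspondence and state our theorems. Section \ref{sec:struc} contains two general observations, which reduce a scaling limit to estimates on clusters. We establish these estimates in Sections \ref{sec:proof1} and \ref{sec:proof2}.

\section{Preliminaries}
\label{sec:pre}
We write $(K)_h=K(K-1)\cdots(K-h+1)$. The constant $C$, and the constants implied by $\lesssim$ and $\asymp$, do not depend on the size of the map. An event holds \textit{with high probability} if its probability tends to $1$.

We often use Bernstein's inequality: a sum of independent centred terms bounded by $b$, with variance at most $w$, exceeds $t$ in absolute value with probability at most $2\exp(-t^2/(2w+bt))$. By \cite[Theorem 4]{Hoe63}, the same bound holds for sampling without replacement. We also need the following form of the cycle lemma.

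\begin{fact}
\label{fact:forest}
Consider $m$ labelled nodes, each with a prescribed number of ordered child positions, and $j$ root positions. Suppose there are $m$ positions in total. Then there are $j\,(m-1)!$ ways to place the nodes in the positions so that a forest results.
\end{fact}

Maps may have loops and multiple edges. A \textit{uniform} map in a finite class is uniform among the rooted maps of that class. We write $M/\alpha$ for the vertex set of $M$, with the graph distance divided by $\alpha$ and the uniform probability measure. Convergence of such spaces is in distribution, for the Gromov--Hausdorff--Prokhorov topology.

\begin{definition}
Let $\ee$ be a normalised Brownian excursion. Given $\ee$, let $Z$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}\ee$. For $s\le t$, put
\[
D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big).
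\]
Let $D^*$ be the largest pseudo-metric on $[0,1]$ which is at most $D^\circ$ and vanishes whenever $\ee_s=\ee_t=\min_{[s,t]}\ee$. The \textit{Brownian sphere} is $[0,1]/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure.
\end{definition}

\begin{theorem}[{\cite[Sections 7 and 8.3]{LG13}}]
\label{thm:reroot}
If $U,U'$ are uniform on $[0,1]$ and $U,U',(\ee,Z)$ are independent, then $D^*(U,U')$ has the same law as $Z_U-\min Z$.
\end{theorem}

\begin{definition}
A \textit{mobile} is a plane tree with white and black vertices, such that
\begin{enumerate}
\item both colours occur and no two white vertices are adjacent,
\item each black vertex carries a cyclic word in the letters $-1,0,+1$ with sum zero,
\item the letters $-1$ and $0$ of this word correspond, in cyclic order, to the edges towards white and black neighbours respectively.
\end{enumerate}
The partial sums of a word define heights. We normalise them so that the two letters $0$ of an edge have the same height, and all letters $-1$ attached to a white vertex start at the same height. The latter is the \textit{label} $\ell$ of that vertex. Labels are defined up to a common constant.
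\end{definition}

We follow the contour of a mobile in the direction in which the words are read. The label then decreases by at most one from each white corner to the next.

\begin{theorem}[{\cite[Section 4.2]{BDG04}}]
\label{thm:bdg}
Planar maps with at least two vertices and a marked vertex $u_*$ are in bijection with mobiles. The bijection preserves automorphisms and has the following properties.
\begin{enumerate}
\item Faces of degree $d$ correspond to black vertices with words of length $d$.
\item Vertices $u\neq u_*$ correspond to white vertices, and $d(u_*,u)=\ell(u)-\min\ell+1$.
\item An edge of the map joins each white corner to the next white corner with a smaller label, or to $u_*$ if there is none.
\end{enumerate}
\end{theorem}

Throughout, the map has $V$ vertices and $f$ faces, the vertex $u_*$ is chosen uniformly, and $v=V-1$ is the number of white vertices.

\section{The pruning correspondence}
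\label{sec:main}
We first define the pieces into which a mobile is cut.

\begin{definition}
Delete the white vertices of a mobile and keep their edges as \textit{legs}. The resulting components are called \textit{clusters}. For a cluster $\xi$, we write $k(\xi)$ for its number of legs, $F(\xi)$ for its number of black vertices, and $\osc(\xi)$ for the largest difference between the labels of two legs. We call $\xi$ \textit{trivial} if $k(\xi)=1$.

A cluster is \textit{rooted} if one leg is distinguished. We then number the legs $1,\dots,k$ in contour order, with the root last, and let $\lambda_j$ be the label of leg $j$ minus that of the root. With indices modulo $k$, we put
\[
\var(\xi,j)=\frac1k\sum_{i=1}^k(\lambda_{i+j}-\lambda_i)^2,\qquad \Theta(\xi)=\sum_{j=1}^k\var(\xi,j).
\]
\end{definition}

These two quantities do not depend on the root. If the root is chosen uniformly, then $\lambda_j$ has mean zero and variance $\var(\xi,j)$.

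In a trivial cluster, all words but one consist of zeros. It is therefore dismantled by repeatedly removing faces of degree one, and finally one face of degree two.

\begin{construction}
\label{con:prune}
Given a mobile with $v\ge2$, we proceed as follows.
\begin{enumerate}
\item We remove all trivial clusters and call the result the \textit{core}. It has $v$ white vertices, $c$ clusters and $K=v+c-1$ legs. Note that $v\le K<2v$.
\item We root the core at a white corner. We root each cluster at the leg pointing towards this corner.
\item We number the visits of the contour to white corners by $0,\dots,K$, where $K$ is the final return. Visit $i$ is at a vertex $u_i$ with label $\ell_i$, and we set $\ell_0=0$.
\item If the contour enters a new cluster $\xi$ right after visit $i$, we declare $i$ an inner node carrying $\xi$. Its $j$-th child is the visit at which the contour leaves $\xi$ through leg $j$. All other visits are leaves.
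\end{enumerate}
\end{construction}

We obtain a plane tree with depth-first order $0,\dots,K$. Its leaves are the last visits to the $v$ white vertices. The $j$-th child of $i$ has label $\ell_i+\lambda_j$, and the last descendant of $i$ is again a visit to $u_i$. The \textit{\L ukasiewicz path} $W$ starts at $W_0=0$ and has increments $k(\xi)-1$ at inner nodes and $-1$ at leaves.

\begin{proposition}
\label{prop:prune}
\begin{enumerate}
\item The number of rooted cores that can be built from $c$ given labelled rooted clusters is $K!/v!$.
\item The ways to glue trivial clusters into a core have the generating series $G(z)^K$, where $z$ counts faces and
\[
G(z)=\tfrac12\big(1+(1-4z)^{-1/2}\big).
\]
\item Let the map be uniform with given $V$ and $f$, or with given face degrees, and root its core uniformly. Given the unrooted non-trivial clusters, their roots are independent and uniform, and the tree is uniform and independent of them.
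\end{enumerate}
\end{proposition}

\begin{proof}
Steps (2)--(4) of the construction are reversible. So (1) follows from Fact \ref{fact:forest}, applied to $c$ labelled inner nodes and $v$ unlabelled leaves.

Branches whose words consist of zeros have the series $q_0$ given by $q_0=z/(1-q_0)$. A trivial cluster has one word with a single letter of each sign, and a sequence of such branches in each of the two gaps. Its series is thus $z/(1-q_0)^2=1-1/G$. Each of the $K$ white corners receives a sequence of trivial clusters, which proves (2).

In both models, the number of ways to restore the trivial clusters depends on the core only through its family of unrooted clusters. Hence (3) follows from (1).
\end{proof}

For the clusters of the core, we write
\[
\sigma^2=\sum_\xi k(\xi)(k(\xi)-1),\qquad \Theta=\sum_\xi\Theta(\xi),\qquad B=\max_\xi\max\big(k(\xi),\osc(\xi)^2\big).
\]

\begin{example}
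In a quadrangulation, each face is a cluster with two legs, and $\lambda_1$ takes the values $-1,0,1$ equally often. Thus $\sigma^2=2f$ and $\Theta\sim2f/3$. We find $\sqrt{2\Theta/\sigma}\sim(8f/9)^{1/4}$, which is the scale of distances in \cite{LG13,Mie13}.
\end{example}

Our proofs have the following structure.
\begin{enumerate}
\item By Proposition \ref{prop:prune}, the labels are sums of independent centred terms along a uniform tree. This holds in spite of the odd faces.
\item If no cluster is too large, the map converges at the scale $\sqrt{2\Theta/\sigma}$.
\item For given $V$ and $f$, the clusters are independent, up to a conditioning on their total size. We control this conditioning by gluing faces if $f\ge V$, and by gluing vertices if $f\le V$.
\item For given face degrees, we determine the frequencies of the words. The clusters then form a subcritical forest.
\end{enumerate}

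\begin{theorem}
\label{thm:main1}
Let $M$ be a uniform planar map with $V$ vertices and $f$ faces. Define $r>0$ and $\alpha>0$ by
\[
\frac fV=\frac{r^2(2+r)}{1+2r},\qquad \alpha^4=\frac{2(1+r)^3}{3r^2(1+2r)}\,V .
\]
If $V\to\infty$ and $f\to\infty$, then $M/\alpha$ converges to the Brownian sphere.
\end{theorem}

\begin{theorem}
\label{thm:main2}
For $f\to\infty$, let $M$ be a uniform planar map with face degrees $d_1,\dots,d_f$ of even sum, which may depend on $f$. Assume that
\begin{enumerate}
\item the empirical law of the $d_i$ converges to a law $\pi$, and $\frac1f\sum_id_i^2\to\sum_dd^2\pi_d<\infty$,
\item $\pi$ has mean greater than $2$ and gives positive mass to the odd integers,
\item $\max_id_i\le f^{1/2-\eps}$ for some fixed $\eps>0$.
\end{enumerate}
Then $M/(\gamma f)^{1/4}$ converges to the Brownian sphere, where $\gamma>0$ depends only on $\pi$.
\end{theorem}

\begin{example}
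Let $n=V+f-2$ be the number of edges in Theorem \ref{thm:main1}. For $V\sim f$, we get $\alpha^4\sim8n/9$, as in \cite{BJM14}. For $f=o(V)$, we get $\alpha^4\sim4n^2/(3f)$, which is the regime of \cite[Conjecture 18]{CKM22}. For $V=o(f)$, we get $\alpha^4\sim V/3$, as for triangulations with $V$ vertices.
\end{example}

\begin{remark}
Theorem \ref{thm:main2} is less general than the bipartite result in \cite{Mar22}. It does not cover degrees of infinite variance, nor sequences with a vanishing but non-zero proportion of odd faces. We also do not address the convergence to the Brownian plane at intermediate scales that is expected in \cite{CKM22}.
\end{remark}

\section{Structural observations}
\label{sec:struc}
Our first observation concerns arbitrary families of clusters.

\begin{proposition}
\label{prop:snake}
Consider a sequence of families of $c$ non-trivial clusters with
\begin{equation}
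\label{eq:hyp}
c\to\infty,\qquad \Theta\asymp\sigma^2,\qquad B\le\sigma c^{-\eps}
\end{equation}
for some fixed $\eps\in(0,1)$. Root and assemble them as in Proposition \ref{prop:prune}(3). Then
\[
\Big(\frac{W_{\lfloor Kt\rfloor}}{\sigma},\ \frac{\ell_{\lfloor Kt\rfloor}}{\sqrt{2\Theta/\sigma}}\Big)_{t\in[0,1]}\longrightarrow(\ee,Z)
\]
in distribution for the uniform topology. Moreover, the empirical law of $i/K$, where $i$ runs over the leaves, converges in probability to Lebesgue measure.
\end{proposition}

\begin{proof}
Put $\delta_0=c^{-\eps}$. We use the inequalities $K\le\sigma^2\le BK$ and $K\le cB$.

\textit{The path.} The increments of $W$ are a uniform permutation of a fixed list, shifted cyclically to the first minimum of its partial sums. Their squares sum to $\sigma^2+1$, and their maximum is $o(\sigma)$. Before the shift, the path converges to a Brownian bridge by \cite[Theorem 24.1]{Bil68}. After the shift, it converges to $\ee$ by \cite{Ver79}. The statement on leaves follows from the law of large numbers for sampling without replacement, since $v>K/2$.

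Let $\delta\ge\delta_0$ and $A\ge C$. Before the shift, an increment over at most $\delta K$ steps exceeds $A\sigma\delta^{2/5}$ in absolute value with probability at most $2\exp(-A\delta^{-1/5}/C)$, by Bernstein's inequality. We apply this to all dyadic intervals of length at least $\delta_0K$. We also apply it to all pairs at distance at most $2\delta_0K$ in a dyadic grid with about $c^2$ points. Between consecutive grid points, $W$ can decrease by at most $O(K/c^2+1)=O(\sigma\delta_0)$. Summing over scales, we find tight random variables $A$ such that
\begin{equation}
\label{eq:holder}
|W_i-W_j|\le A\sigma\max(|i-j|/K,\delta_0)^{2/5}\qquad\text{for all }i,j.
\end{equation}
The shift changes $A$ only by a bounded factor.

\textit{Ancestral lines.} A \textit{slot} is a pair $(\xi,j)$ with $1\le j\le k(\xi)$. Put $\rho(\xi,j)=k(\xi)-j$. If $a$ is an ancestor of $i$, then $W_i-W_a$ is the sum of $\rho$ over the slots on the line from $a$ to $i$. For a uniform slot, $\rho$ and $\var$ lie in $[0,B]$ and have means $\sigma^2/(2K)$ and $\Theta/K$.

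Let $h=\lceil Kc^{-\eps/2}/\sigma\rceil$. Then $h\to\infty$, $h\le c$ and $h^2=o(K)$. Fix $g\le h$, distinct clusters $\xi_1,\dots,\xi_{g+1}$ and slots $(\xi_i,j_i)$ for $i\le g$. Consider the event that $\xi_{i+1}$ occupies the slot $(\xi_i,j_i)$ for all $i\le g$. Merging these nodes into one and using Fact \ref{fact:forest}, we see that it has probability $1/(K)_g\le2K^{-g}$. So the expected number of such lines whose slots lie in a given set is at most $2c$ times the probability of this set for $g$ independent uniform slots.

For $g=h$, the sums of $\rho$ and of $\var$ over independent slots have means of order $\sigma c^{-\eps/2}$. By Bernstein's inequality, they are within a factor $1\pm c^{-\eps/8}$ of their means, except with probability $C\exp(-c^{\eps/4}/C)$. Hence, with high probability, this holds on all lines of length $h$, and on all shorter lines both sums are $O(\sigma c^{-\eps/2})$. Any ancestral line splits into such lines and one last slot.

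We condition on a tree with this property. Then $\ell_i-\ell_j$ is a sum of independent centred terms bounded by $\sqrt B$, one for each cluster between $i$ and $j$. The value of $W$ at the last common ancestor of $i\le j$ is $\min_{[i,j]}W+O(B)$. Thus, uniformly in $i$ and $j$,
\begin{equation}
\label{eq:var}
\operatorname{Var}(\ell_i-\ell_j)=\Big(\frac{2\Theta}{\sigma^2}+o(1)\Big)\Big(W_i+W_j-2\min_{[i,j]}W\Big)+O(\sigma c^{-\eps/2}).
\end{equation}

\textit{The labels.} Since $B=o(\sigma)$, Lindeberg's theorem and \eqref{eq:var} give the convergence of the finite-dimensional marginals, jointly with $W$. For tightness, let $\delta\ge\delta_0$ and $|i-j|\le\delta K$. By \eqref{eq:holder} and \eqref{eq:var}, the variance is at most $CA\sigma\delta^{2/5}$, where we may assume $A\ge1$. Bernstein's inequality gives
\[
\PP\big(|\ell_i-\ell_j|>\sqrt\sigma\,\delta^{1/10}\big)\le2\exp\big(-\delta^{-1/5}/(CA)\big).
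\]
This is summable over all dyadic intervals of length at least $\delta_0K$, with a total that tends to zero with the largest length considered.

It remains to treat pairs with $|i-j|\le2\delta_0K$. Replacing a leaf by its parent changes the label by at most $\sqrt B$. This leaves at most $c^2$ pairs of inner nodes, which satisfy the same bound with $\delta\asymp\delta_0$. A union bound completes the proof.
\end{proof}

Our second observation passes from labels to distances.

\begin{proposition}
\label{prop:metric}
Let $M$ be uniform with given $V$ and $f$, or with given face degrees. Suppose that, with high probability, its clusters satisfy \eqref{eq:hyp} and $2\Theta/\sigma=(1+o(1))\alpha^2$, where $\alpha$ is deterministic. Then $M/\alpha$ converges to the Brownian sphere.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:prune} and \ref{prop:snake}, the pair $(W/\sigma,\ell/\alpha)$ converges to $(\ee,Z)$. A trivial cluster only repeats a visit to the same vertex. Following the edges of Theorem \ref{thm:bdg}(3) from $u_i$ and $u_j$ until they meet, we therefore get
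\[
d(u_i,u_j)\le\ell_i+\ell_j-2\min\ell+2,
\]
where the minimum may be taken over either cyclic interval between $i$ and $j$. So the functions $d(u_{\lfloor Ks\rfloor},u_{\lfloor Kt\rfloor})/\alpha$ are tight. Along a subsequence, they converge jointly with $(\ee,Z)$ to a continuous pseudo-metric $D\le D^\circ$. We may assume that the convergence is almost sure.

Suppose that $\ee_s=\ee_t$ and $\ee>\ee_s$ on $(s,t)$, and fix $s<s'<t'<t$. Let $i$ be the last common ancestor of $\lfloor Ks'\rfloor$ and $\lfloor Kt'\rfloor$, and let $j$ be its last descendant. We have $W\ge W_i$ on $[i,j]$, and $W_i/\sigma\to\min_{[s',t']}\ee>\ee_s$. Hence, eventually, $[i,j]$ lies in $[Ks,Kt]$, while it contains the two chosen nodes. Since $u_i=u_j$, letting $s'\to s$ and $t'\to t$ gives $D(s,t)=0$. The local minima of $\ee$ are distinct, so any two times identified by $\ee$ are linked by at most two such pairs. It follows that $D\le D^*$.

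The distance between two independent uniform vertices has the same law as the distance from $u_*$ to a uniform vertex. By the statement on leaves and Theorem \ref{thm:bdg}(2), $D(U,U')$ therefore has the law of $Z_U-\min Z$. Theorem \ref{thm:reroot} and $D\le D^*$ force $D(U,U')=D^*(U,U')$ almost surely. By continuity, $D=D^*$. Uniform convergence of the distances, together with the statement on leaves, gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}
\label{sec:proof1}
We first choose a law on clusters with the right means. We then condition on the total size. We use the notation
\[
N=\min(V,f),\quad L_1=(1+1/r)^2,\quad L_2=(1+r)^2,\quad L=\max(L_1,L_2),\quad \Lambda=\frac{(1+r)^3}{r^2(1+2r)}.
\]
Then $V\asymp NL_1$, $f\asymp NL_2$ and $\Lambda\asymp L_1$. All constants are uniform in $r$.

\subsection{Weights on clusters}
Let $\Psi(R,z)=\sum_\xi R^{k(\xi)}z^{F(\xi)}$, summed over rooted clusters. Let $q$ be the series of the branches that can be attached to a letter $0$. We give the letters $-1,0,+1$ the weights $R,q,1$. Let $p$ be the series of the words that start with $+1$ and return to height zero only at their end. Decomposing words at their returns to a given height, we get
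\begin{equation}
\label{eq:pq}
p=\frac R{1-p-q},\qquad q=\frac z{1-q-2p},\qquad\Psi=pq .
\end{equation}
We fix the values
\[
p=\frac1{2(1+r+r^2)},\qquad q=r^2p,\qquad R=(1+r)^2p^2,\qquad z=r^3(2+r)p^2,
\]
which solve \eqref{eq:pq}, and put $x=R-pq=(1+2r)p^2$. Note that $z\asymp L_1^{-3/2}$, $x\asymp L_2^{-3/2}$ and $1-4z\asymp1/L_2$. Replacing $r$ by $1/r$ exchanges $x$ and $z$.

For $t=rp/(10(1+r))$, let $p'=p+t$ and $q'=q+3rt/2$. The corresponding parameters $R'=p'(1-p'-q')$ and $z'=q'(1-q'-2p')$ satisfy
\[
R'-R=(r/2+r^2)pt-(1+3r/2)t^2,\qquad z'-z=r^2pt-(3r+9r^2/4)t^2 .
\]
Therefore
\begin{equation}
\label{eq:room}
1+\frac1{40L_1}\le\frac{R'}R\le2,\qquad \frac{z'}z\ge1+\frac1{40L_2},\qquad p'q'\le\min(4pq,R').
\end{equation}
The series are the least solution of the first two equations in \eqref{eq:pq}, so $\Psi(R',z')\le p'q'$. The linear terms in $t$ above are positive. Hence the Jacobian matrix of the right-hand sides at $(p,q)$ has spectral radius less than one. By convexity, our values $(p,q)$ are the least solution at $(R,z)$.

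\begin{lemma}
\label{lem:derivatives}
At these values, we have
\[
\partial_R\Psi=1,\qquad z\,\partial_z\Psi=x\frac fV,\qquad R^2\partial_R^2\Psi=6x\Lambda,\qquad\sum_\xi R^{k(\xi)}z^{F(\xi)}\Theta(\xi)=x\Lambda .
\]
\end{lemma}

\begin{proof}
Put $E=1-2p-2q$. At fixed $z$, equations \eqref{eq:pq} give $dq=2q\,dp/E$ and $d(R-\Psi)=(E^2-4pq)\,dp/E$. At our point, $E=2rp$. So $d(R-\Psi)=0$, $dR=r(1+r)p\,dp$ and $d^2(R-\Psi)=-6(1+r)\,dp^2$. This gives the first and third formulas. At fixed $R$, we have $dq=r(2+r)\,dp$ and find $\partial_z\Psi=1/r$, which gives the second.

In the last sum, we may replace $\Theta(\xi)$ by $\sum_j\lambda_j^2$. We mark a leg $j$ other than the root and follow the path from the root to it. Each black vertex on this path has two marked letters, whose heights we measure at their midpoints. We redistribute the weights, so that both letters $\pm1$ have weight $\sqrt R$. The words leading from height $0$ to height $h$ then have total weight $\beta^{|h|}/(1-q-2p)$, where $\beta=p/\sqrt R=1/(1+r)$. If the marked letters differ in height by $h$, the vertex and its unmarked letters contribute
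\[
\frac{z\,\beta^{2|h|}}{(1-q-2p)^2}=\frac{1-\beta}{1+\beta}\,\beta^{2|h|}.
\]
Here $h\in\mathbb Z+\frac12$ if exactly one marked letter is a leg, and $h\in\mathbb Z$ otherwise. The only exception is the case of two legs with $h=0$, which does not contribute to the sum.

Let $a(t)$ and $b(t)$ be the sums of these weights times $e^{th}$, over $\mathbb Z$ and over $\mathbb Z+\frac12$ respectively. The two marked legs contribute $R$. So our sum is $R$ times the second derivative of $a+b^2/(1-a)$ at $0$. The functions $a$ and $b$ are even, and $a(0)+b(0)=1$. This derivative is therefore
\[
2(a+b)''(0)=\frac{\beta}{(1-\beta)^2}=\frac{1+r}{r^2}.\qedhere
\]
\end{proof}

A \textit{dressed cluster} is a rooted non-trivial cluster with a sequence of trivial clusters glued next to each leg. We count the glued faces in $F$. Put $\tilde R=R/G(z)$. By Proposition \ref{prop:prune}(2), the series $\tilde\Psi(\tilde R,z)$ of dressed clusters satisfies the identity
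\begin{equation}
\label{eq:dressed}
\tilde R-\tilde\Psi(\tilde R,z)=R-\Psi(R,z).
\end{equation}
We give a dressed cluster the probability $\tilde R^kz^F/\tilde\Psi$, and set
\[
\theta=\tilde\Psi/\tilde R=1-x/\tilde R,\qquad c_0=v\theta/(1-\theta)=v\tilde\Psi/x .
\]

\begin{lemma}
\label{lem:moments}
We have $\theta\le1/2$, $\theta\asymp1/L_1$, $c_0\asymp N$ and
\[
c_0\EE[k-1]=v,\qquad c_0\EE[F]=fv/V,\qquad c_0\EE[k(k-1)]=6v\Lambda,\qquad c_0\EE[\Theta(\xi)]=v\Lambda .
\]
The variables $k/L_1$ and $F/L_2$ have uniformly bounded exponential moments of some positive order. Every moment of $\osc^2/L_1$ is uniformly bounded.
\end{lemma}

\begin{proof}
Since $\partial_R(R-\Psi)=0$, the four means follow from \eqref{eq:dressed} and Lemma \ref{lem:derivatives}. We also get $\EE[k]=1/\theta$, so $\theta\le1/2$. Jensen's inequality $\EE[k(k-1)]\ge\EE[k]\,\EE[k-1]$ gives $\theta\ge1/(6\Lambda)$. For $r\le1$, we have $\tilde\Psi\le pq\lesssim r^2$ and $\tilde R\asymp1$. Thus $\theta\asymp1/L_1$ and $c_0\asymp N$.

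By \eqref{eq:room}, the non-trivial part of $\Psi(R',z')$ is at most
\[
\min\big(p'q',\ R'/G(z')\big)\lesssim\min(pq,\tilde R)\lesssim\tilde\Psi .
\]
For small $\eta$, multiplying $z$ by $e^{\eta/L_2}$ multiplies $G(z)$ by at most $e^{C\eta/L_1}$, because $z/(1-4z)\lesssim L_2/L_1$. So \eqref{eq:room} yields $\tilde\Psi(\tilde Re^{\eta/L_1},ze^{\eta/L_2})\lesssim\tilde\Psi$ for a fixed $\eta>0$.

For $r\ge1$, the last claim follows from $\osc\le k$. For $r\le1$, we condition on the tree of black vertices and on the number of letters of each kind in each word. The words are then uniform, given their first letters. The range of heights in each word thus has Gaussian tails at scale $\sqrt k$. The sum of these at most $F$ ranges bounds $\osc$, and $L_2\asymp1$.
\end{proof}

\subsection{Gluing and the total size}
Let $c$ be negative binomial, with $\PP(c=j)=\binom{v+j-1}j\theta^j(1-\theta)^v$ and mean $c_0$. Let $\xi_1,\dots,\xi_c$ be independent dressed clusters, and consider the event
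\[
\mathcal A=\Big\{\sum_i(k(\xi_i)-1)=v-1,\quad\sum_iF(\xi_i)=f\Big\}.
\]
A given list in $\mathcal A$ has probability
\[
\frac{v\,x^vz^f}{\tilde R}\cdot\frac{K!}{v!\,c!}.
\]
By Proposition \ref{prop:prune}, conditioning on $\mathcal A$ therefore gives the clusters of $M$, biased by the number $K\in[v,2v]$ of roots. So it suffices to verify the hypotheses of Proposition \ref{prop:metric} under $\PP(\,\cdot\mid\mathcal A)$. Let $m(V,f)$ count unrooted maps, weighted by the inverse of their number of automorphisms. As $\tilde R\asymp x$, summing over lists gives
\begin{equation}
\label{eq:count}
\PP(\mathcal A)\asymp V^3x^{-2}\,x^Vz^f\,m(V,f)\asymp(NL)^3\,x^Vz^f\,m(V,f).
\end{equation}

\begin{lemma}
\label{lem:l}
For large $N$, we have $\PP(\mathcal A)\gtrsim1/(LN)$.
\end{lemma}

\begin{proof}
The right-hand side of \eqref{eq:count} is invariant under duality of maps, so we may assume $r\le1$. Then $z\asymp L^{-3/2}$, $\tilde\Psi\asymp1/L$ and $4\tilde R\ge e^{-C/L}$. Among rooted clusters with $k$ legs, $\binom{2k-1}k$ have one black vertex and $2k\,4^{k-1}$ have two. So $(k,F)$ takes each value in the box
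\[
\{\lceil L\rceil+1,\dots,2\lceil L\rceil\}\times\{1,2\}
\]
with probability $\gtrsim1/L$. We may thus sample $(k,F)$ by tossing a coin of fixed bias, and taking a uniform point of the box if it shows heads.

Replace these uniform points by their means. By Lemma \ref{lem:moments} and Chebyshev's inequality, the following holds with probability at least $1/2$: the number of heads is of order $N$, and the two sums in $\mathcal A$ are within $O(L\sqrt N)$ and $O(\sqrt N)$ of their targets. The two coordinates of the sum of the uniform points are independent, symmetric, unimodal and asymptotically normal. Hence they take the required values with probabilities $\gtrsim1/(L\sqrt N)$ and $\gtrsim1/\sqrt N$.
\end{proof}

The factor $1/L$ may be smaller than any power of $N$. The next lemma recovers it, by gluing faces in the first case and vertices in the second.

\begin{lemma}
\label{lem:glue}
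\begin{enumerate}
\item Let $r\ge1$. Given $c$ and the clusters without their dressing, $\mathcal A$ has probability $\lesssim1/L$.
\item Let $r\le1$ and $j\gtrsim L$. Then $\PP(k=j,F=m)\lesssim L^{-1}\sqrt m\ \PP(k>j,F=m)$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The numbers of faces glued next to the legs are independent. Since $G(z)\asymp\sqrt L$, each equals $i$ with probability $\lesssim(L(i+1))^{-1/2}$. The sum of two of them therefore takes any given value with probability $\lesssim1/L$. On $\mathcal A$, there are at least two legs.

(2) In the undressed cluster, choose the first black vertex with the largest number $g\ge j/m$ of legs. We fix all data except the arrangement of its word. In particular, we fix its first letter, its ordered branches and its ordered dressings. For $1\le i\le L$, we add $i$ letters of each sign, rearrange the word freely, and leave the last $i$ legs undressed. This multiplies the number of words by at least
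\[
\prod_{l=g}^{g+i-1}\frac{2(2l+1)}{l+1}\gtrsim4^i\sqrt{\frac g{g+i}}\gtrsim\frac{4^i}{\sqrt m}.
\]
The enlarged vertex is the only one with the most legs, so the fixed data can be recovered. As $(4\tilde R)^i\gtrsim1$, we get $\PP(k=j+i,F=m)\gtrsim m^{-1/2}\,\PP(k=j,F=m)$. It remains to sum over $i$.
\end{proof}

\subsection{Conclusion}
Call a dressed cluster \textit{small} if $k\le L_1N^{1/20}$ and, in the case $r\le1$, also $F\le N^{1/20}$. Call a list \textit{typical} if
\begin{itemize}
\item its length is within $N^{2/3}$ of $c_0$, and all its entries are small,
\item the sums of $k(k-1)$ and of $\Theta(\xi)$ are within $L_1^2N^{3/4}$ of $6v\Lambda$ and $v\Lambda$ respectively.
\end{itemize}
Since $\Theta(\xi)\le k\osc^2$, all moments of both summands, divided by $L_1^2$, are bounded. By Rosenthal's inequality and Lemma \ref{lem:moments}, the list $\xi_1,\dots,\xi_c$ is typical except with probability $O(N^{-A})$, for every $A$. The same holds after removing the entry with a given index.

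Let $r\ge1$. Being typical does not depend on the dressing. By Lemmata \ref{lem:l} and \ref{lem:glue}(1), the list is typical with high probability given $\mathcal A$. Since $\osc\le k$, we then have $B\lesssim N^{1/10}$.

Let $r\le1$. On $\mathcal A$, we have $c\le f=N$, so some entry $\xi_i$ has $k\ge v/f\gtrsim L$. Given the other entries, $\mathcal A$ prescribes its values of $k$ and $F\le N$. By Lemma \ref{lem:glue}(2), these values have probability $\lesssim\sqrt N/L$, and probability $O(N^{-A}/L)$ if they are not those of a small cluster. We sum over $i\le N$ and divide by $\PP(\mathcal A)$. With high probability given $\mathcal A$, the list thus consists of a typical list and one more small entry.

The event $\mathcal A$ does not involve the arrangement of the words. As in the proof of Lemma \ref{lem:moments}, we get $\osc\le F\sqrt k\log N$ for all clusters with high probability. Hence $B\le L_1N^{1/5}$, and the extra entry is negligible in both sums.

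In both cases, we have with high probability
\[
c\asymp N,\qquad\sigma^2\sim6v\Lambda\asymp L_1^2N,\qquad\Theta\sim v\Lambda,\qquad B\le L_1N^{1/5}.
\]
So \eqref{eq:hyp} holds, and $(2\Theta/\sigma)^2\sim2V\Lambda/3=\alpha^4$. Proposition \ref{prop:metric} completes the proof.\qed

\section{Proof of Theorem \ref{thm:main2}}
\label{sec:proof2}
Let $2m>2$ be the mean of $\pi$, and put $\Delta=\max_id_i$ and $n'=v+f$. By Euler's formula, $n'\sim mf$ and $v\sim(m-1)f$.

We label the faces and root the whole mobile at a uniform white corner. We read each word from the letter that points towards the root. The word has type $\circ$ if this letter is $-1$, and type $\bullet$ if it is $0$. Let $\zeta$ be the number of zeros after the first letter. Let $s$ be the number of words of type $\bullet$, and $\zeta_\circ$ the sum of $\zeta$ over the words of type $\circ$. Since there are odd faces, $s\ge1$.

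An assignment of words to the faces comes from a mobile if and only if $\sum_i\zeta_i=s$ and $\zeta_\circ>0$. We then call it \textit{admissible}. By Fact \ref{fact:forest}, there are $(s-1)!\,\zeta_\circ$ ways to form the $f-s$ clusters, and $(n'-s-1)!/v!$ ways to assemble them. Up to polynomial factors, the probability of an admissible assignment is therefore proportional to $s!\,(n'-s)!$.

\subsection{The words}
For $y>0$, let $\nu_d$ be the law on words of length $d$, of either type, that is proportional to $y^\zeta$. We claim that
\begin{equation}
\label{eq:identity}
\EE_{\nu_d}[\zeta]=\frac y{2+y}\big(d-\nu_d(\bullet)\big).
\end{equation}
This is clear for $d=1$. For $d\ge2$, let $P_h$ and $Q_h$ be the coefficients of $u^h$ in the $(d-1)$-th and $(d-2)$-th powers of $u+y+u^{-1}$. The two types have total weights $P_1$ and $P_0$, and
\begin{gather*}
P_0+P_1=(1+y)Q_0+(2+y)Q_1+Q_2,\\
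\partial_y(P_0+P_1)=(d-1)(Q_0+Q_1),\qquad P_1=(d-1)(Q_0-Q_2).
\end{gather*}
Hence $(2+y)\,\partial_y(P_0+P_1)=d(P_0+P_1)-P_0$, which is \eqref{eq:identity}.

The quantity $\sum_d\pi_d\nu_d(\bullet)$ is at most $1<m$. As $y\to0$, it tends to the mass of the odd integers. So we can fix $y$, depending only on $\pi$, such that the first of the following equalities holds; the second then follows from \eqref{eq:identity}:
\begin{equation}
\label{eq:y}
\sum_d\pi_d\,\nu_d(\bullet)=\frac{my}{1+y}=\sum_d\pi_d\,\EE_{\nu_d}[\zeta].
\end{equation}

\begin{lemma}
\label{lem:words}
For each word $w$ of length $d$, the proportion of faces with word $w$ converges in probability to $\pi_d\nu_d(w)$.
\end{lemma}

\begin{proof}
Let $f_d$ be the number of faces of degree $d$, and $s^*=\sum_df_d\nu_d(\bullet)$. By \eqref{eq:y}, we have $s^*/(n'-s^*)\to y$. For $0\le s\le f$, let $\mathbb Q_s$ be the law of the following experiment.
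\begin{itemize}
\item We draw $s$ independent words of type $\bullet$, choosing $w$ with probability $f_d\nu_d(w)/s^*$.
\item We make $n'-s$ further independent draws. Each gives a word $w$ of type $\circ$ with probability $f_d\nu_d(w)/(n'-s^*)$, or a blank with probability $v/(n'-s^*)$.
\end{itemize}
Let $\nu=\prod_i\nu_{d_i}$. Consider an admissible multiset of words, $s$ of which have type $\bullet$. The probability of drawing it, together with $v$ blanks, is its $\nu$-probability times
\begin{equation}
\label{eq:aux}
\frac{s!\,(n'-s)!}{(s^*)^s(n'-s^*)^{n'-s}}\cdot\frac{v^v}{v!}\prod_d\frac{f_d^{f_d}}{f_d!}.
\end{equation}
An admissible assignment has $\nu$-probability proportional to $y^s$. So the law of our multiset is proportional to these $\mathbb Q_s$-probabilities, up to factors $e^{o(f)}$.

We show that their total is at least $e^{-o(f)}$. There are $O(\sqrt f)$ distinct degrees. By Stirling's formula, \eqref{eq:aux} is thus $e^{o(f)}$ when $s=s^*+o(f)$. Under $\nu$, with high probability, all words have their limiting frequencies and $s=s^*+o(f)$. By \eqref{eq:y}, the even integer $\sum_i\zeta_i-s$ is then $o(f)$. Fix $d\ge3$ with $\pi_d>0$. Exchanging the words $(0,\dots,0)$ and $(0,+1,-1,0,\dots,0)$ of length $d$ preserves $s$ and changes this integer by $2$. So $o(f)$ exchanges make the assignment admissible. They cost a factor $e^{o(f)}$ in weight and multiplicity, which proves the lower bound.

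Under each $\mathbb Q_s$, the numbers of blanks and of copies of $w$ are within $\delta f$ of their means, except with probability $Ce^{-\delta^2f/C}$. By the lower bound, the same holds for our multiset with high probability. The number of blanks is $v\asymp f$, and its mean is $v(n'-s)/(n'-s^*)$. This forces $s=s^*+O(\delta f)$. So there are $f_d\nu_d(w)+O(\delta f)$ copies of $w$.
\end{proof}

\subsection{The clusters}
Let $o_i$ be the range of heights in the word of face $i$. Given the types and the numbers $\zeta_i$, the words are uniform. So $o_i/\sqrt{d_i}$ has Gaussian tails. With high probability, all $o_i$ are at most $\sqrt\Delta\log f$. By assumption (1), the sum
\begin{equation}
\label{eq:ui}
\frac1f\sum_{i:\,d_i>A}\big(d_i^2+d_io_i^2\big)
\end{equation}
has bounded expectation, which tends to zero uniformly as $A\to\infty$.

There are words of type $\circ$ with $\zeta>0$ in every length $d\ge3$. So Lemma \ref{lem:words} gives $s\asymp\zeta_\circ\asymp f$ with high probability. The average of $\zeta$ over the words of type $\bullet$ is then $1-\zeta_\circ/s\le\mu$, for a constant $\mu<1$.

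We now condition on the words. The clusters are formed by a uniform bijection between the words of type $\bullet$ and the $s$ non-initial zeros, conditioned to create no cycle. This condition has probability $\zeta_\circ/s\gtrsim1$, so we may drop it when proving statements in probability. Then any $j$ compatible attachments occur together with probability $1/(s)_j$, which is $(1+o(1))s^{-j}$ for $j=o(\sqrt f)$.

\textit{The largest cluster.} The expected number of descending paths of length $h=\lceil\log^2f\rceil$ is $O(f\mu^{h})$. So, with high probability, there is none, and all clusters have $\osc\lesssim\sqrt\Delta\log^3f$.

Explore a cluster from its root. This samples words of type $\bullet$ without replacement. If the cluster contains more than $t$ of them, the first $t$ satisfy $\sum(\zeta-1)>-\Delta$. The summands have mean at most $\mu-1$ and bounded variance, and are bounded by $\Delta$. For $t=\lceil\Delta\log^2f\rceil$, Bernstein's inequality bounds the probability of this event by $2\exp(-\log^2f/C)$. In the same way, the total degree of these $t$ faces is $O(t)$. Hence, with high probability,
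\begin{equation}
\label{eq:B}
B\le\Delta\log^7f .
\end{equation}

\textit{The two sums.} The number $\sigma^2$ counts ordered pairs of distinct legs in the same cluster. Each pair is joined by a path, which consists of a top face and at most two descending branches. Consider the paths with at most $A$ faces, all of degree at most $A$. They have finitely many shapes. By Lemma \ref{lem:words} and the formula $1/(s)_j$, the number of occurrences of each shape, divided by $f$, has converging mean and vanishing variance.

Now consider all paths with branches of lengths $h_1,h_2\le h$. The expected number of pairs they join is at most $C\mu^{h_1+h_2}\sum_id_i^2$. Indeed, the top face contributes at most $d_i^2$, each intermediate face contributes a factor at most $\mu$, and each end face contributes a bounded factor. If we require a specified face of the path to have degree greater than $A$, we gain a factor that tends to zero as $A\to\infty$, by \eqref{eq:ui}. So $\sigma^2/f$ converges in probability to a constant $\gamma_1$, which depends only on $\pi$.

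The same argument applies to $\Theta'=\sum_\xi\sum_j\lambda_j^2$. If the path from the root of a cluster to leg $j$ has $g$ faces, then $\lambda_j^2\le g\sum o_i^2$, summed over these faces. By \eqref{eq:ui}, such legs contribute $O(g^2\mu^gf)$ in expectation, with the same gain for a large degree. So $\Theta'/f$ converges in probability to a constant $\gamma_2$.

Given the unrooted clusters, their roots are independent and uniform. Hence $\Theta'$ has conditional mean $\Theta$ and conditional variance at most $B^2\Theta$. By \eqref{eq:B} and assumption (3), $B^2=o(f)$. Therefore $\Theta/f\to\gamma_2$ in probability.

Both constants are positive. First, $\sigma^2\ge2(v-1)$. Second, fix $d\ge3$ with $\pi_d>0$. Attaching the word $(0,-1,+1,0,\dots,0)$ to a zero of the word $(-1,0,\dots,0,+1)$ creates a leg with $\lambda_j=-1$, and this shape occurs with positive density.

Finally, the number $c$ of non-trivial clusters satisfies $\sigma^2/B^2\le c\le f$. So \eqref{eq:hyp} holds with high probability, with a smaller value of $\eps$. Proposition \ref{prop:metric} now gives the theorem, with $\gamma=4\gamma_2^2/\gamma_1$.\qed

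\begin{thebibliography}{CKM22}
\bibitem[AA21]{AA21} L. Addario-Berry and M. Albenque, \emph{Convergence of non-bipartite maps via symmetrization of labeled trees}, Ann. H. Lebesgue 4 (2021).
\bibitem[Arq85]{Arq85} D. Arqu\`es, \emph{Une relation fonctionnelle nouvelle sur les cartes planaires point\'ees}, J. Combin. Theory Ser. B 39 (1985).
\bibitem[BCR93]{BCR93} E. A. Bender, E. R. Canfield and L. B. Richmond, \emph{The asymptotic number of rooted maps on a surface II: enumeration by vertices and faces}, J. Combin. Theory Ser. A 63 (1993).
\bibitem[BDG04]{BDG04} J. Bouttier, P. Di Francesco and E. Guitter, \emph{Planar maps as labeled mobiles}, Electron. J. Combin. 11 (2004).
\bibitem[Bil68]{Bil68} P. Billingsley, \emph{Convergence of probability measures}, Wiley, 1968.
\bibitem[BJM14]{BJM14} J. Bettinelli, E. Jacob and G. Miermont, \emph{The scaling limit of uniform random plane maps, via the Ambj{\o}rn--Budd bijection}, Electron. J. Probab. 19 (2014).
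\bibitem[CKM22]{CKM22} N. Curien, I. Kortchemski and C. Marzouk, \emph{The mesoscopic geometry of sparse random maps}, J. \'Ec. polytech. Math. 9 (2022), arXiv:2112.10719.
\bibitem[DN18]{DN18} N. Do and P. Norbury, \emph{Pruned Hurwitz numbers}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem[FG14]{FG14} \'E. Fusy and E. Guitter, \emph{The three-point function of general planar maps}, J. Stat. Mech. (2014), P09012.
\bibitem[Hah18]{Hah18} M. A. Hahn, \emph{Bi-pruned Hurwitz numbers}, arXiv:1810.03565.
\bibitem[Hoe63]{Hoe63} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).
\bibitem[JS15]{JS15} S. Janson and S. \"O. Stef\'ansson, \emph{Scaling limits of random planar maps with a unique large face}, Ann. Probab. 43 (2015).
\bibitem[KM23]{KM23} I. Kortchemski and C. Marzouk, \emph{Large deviation local limit theorems and limits of biconditioned trees and maps}, Ann. Appl. Probab. 33 (2023).
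\bibitem[LG13]{LG13} J.-F. Le Gall, \emph{Uniqueness and universality of the Brownian map}, Ann. Probab. 41 (2013).
\bibitem[Mar18]{Mar18} C. Marzouk, \emph{Scaling limits of random bipartite planar maps with a prescribed degree sequence}, Random Structures Algorithms 53 (2018).
\bibitem[Mar22]{Mar22} C. Marzouk, \emph{On scaling limits of random trees and maps with a prescribed degree sequence}, Ann. H. Lebesgue 5 (2022).
\bibitem[Mie08]{Mie08} G. Miermont, \emph{Invariance principles for spatial multitype Galton--Watson trees}, Ann. Inst. Henri Poincar\'e Probab. Stat. 44 (2008).
\bibitem[Mie13]{Mie13} G. Miermont, \emph{The Brownian map is the scaling limit of uniform random plane quadrangulations}, Acta Math. 210 (2013).
\bibitem[MM03]{MM03} J.-F. Marckert and A. Mokkadem, \emph{The depth first processes of Galton--Watson trees converge to the same Brownian excursion}, Ann. Probab. 31 (2003).
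\bibitem[Ver79]{Ver79} W. Vervaat, \emph{A relation between Brownian bridge and Brownian excursion}, Ann. Probab. 7 (1979).
\end{thebibliography}
\end{document}
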